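\documentclass{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sY}{\mathsf{Y}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Weights of supersingular representations over ramified fields}
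\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a ramified finite extension $F/\Q_p$, and let $K$ be a special parahoric subgroup. We prove that every irreducible mod $p$ representation of $K$ is contained in an irreducible admissible \emph{supersingular} representation of $G$. In particular all the universal supersingular modules of $G$ are nonzero. This answers a question of Abe, Henniart, Herzig and Vign\'eras for every ramified $F$, with no restriction on the group, the weight, the prime $p$ or the degree of $F$. Along the way we show that every $p$-adic reductive group carries ordinary mod $p$ automorphic forms of any given nebentypus.
\end{abstract}

\maketitle

\section{Introduction}

Supersingular representations are the building blocks of the mod $p$ representation theory of a $p$-adic reductive group $G={\bf G}(F)$. By \cite{AHHV17a}, every irreducible admissible representation of $G$, over an algebraically closed field $k$ of characteristic $p$, is obtained from a supersingular representation of a Levi subgroup by an explicit recipe. Very little is known about the building blocks themselves.

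They are defined by Hecke eigenvalues. Fix a special parahoric subgroup $K\subset G$. A \emph{weight} is an irreducible smooth $k$-representation $V$ of $K$. A character $\chi$ of the center $\mathcal{Z}(V)$ of $\End_G(\ind_K^GV)$ is \emph{supersingular} if it does not factor through the Satake homomorphism of any proper Levi subgroup. The supersingular representations containing $V$ are the irreducible admissible quotients of the universal modules
$$
\pi(V,\chi)=\chi\otimes_{\mathcal{Z}(V)}\ind_K^GV,\qquad \chi \text{ supersingular}.
$$
It is not clear from the definition that these modules are nonzero. Whether they are is Question 12 in the list of Abe, Henniart, Herzig and Vign\'eras \cite{AHHV17b}.

In rank one the question can be studied on the tree, and $\ind_K^GV$ is known to be free over the Hecke algebra for $\GL_2$ \cite{BL94} and for unramified $U(2,1)$ \cite{Xu16}. For split groups of higher rank, Gro\ss e-Kl\"onne \cite{GK14} gave a sufficient criterion for freeness and verified it in a number of cases. For $\GL_n$ over an unramified field, \cite{FLLMR26} uses Galois representations to show that $\pi(V,\chi)$ has infinite length for sufficiently generic weights in certain alcoves. For an arbitrary group, Herzig, Kozio\l{} and Vign\'eras \cite{HKV20} proved that at least one supersingular representation exists. Their theorem does not allow one to prescribe the weight.

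In this paper $\bf G$, $V$ and $p$ are arbitrary. Our only hypothesis concerns the field: we assume $F/\Q_p$ is \emph{ramified}. If $\varpi$ is a uniformizer of the ring of integers $\OO$, this says that
\begin{equation}\label{RAM}
p\in \varpi^2\OO.
\end{equation}

\begin{thm}\label{intromain}
Let $\bf G$ be a connected reductive group over a ramified finite extension $F/\Q_p$. Then every weight $V$ is contained in an irreducible admissible supersingular representation of $G$. Moreover $\pi(V,\chi)\neq 0$ for every supersingular $\chi$.
\end{thm}

For ramified $F$ this strengthens the main theorem of \cite{HKV20} over algebraically closed coefficients, and gives a new proof of it. We do not settle the question for unramified $F$, and we do not treat local fields of characteristic $p$.

Theorem \ref{main} is more precise. As in \cite{HKV20}, the representations are found as subquotients of $C^\infty(\Gamma\backslash G,k)$ for a cocompact lattice $\Gamma$, and one lattice works for all weights. The input, however, consists of \emph{ordinary} forms.

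Section \ref{prelim} collects facts about traces along unipotent groups. In Section \ref{quot} we divide a $K$-injective admissible representation $\Pi$ by the images of all parabolic inductions, and we show that essentially no new ordinary vectors appear. In Section \ref{locate} we show that the quotient contains every weight, provided $\Pi$ has enough ordinary vectors. The weight is detected by a cup product in the cohomology of a finite unipotent group over $\OO/\varpi^2$, and this is where (\ref{RAM}) enters. In Section \ref{global} we produce the ordinary vectors by a congruence for traces of Hecke operators. Section \ref{concl} puts these results together.

\section{Preliminary remarks for unipotent groups}\label{prelim}

\subsection{Notation}
For now $F/\Q_p$ is any finite extension. Representations are smooth and have coefficients in $k$, unless stated otherwise. We write $\Ind$ for smooth induction and $\ind$ for compact induction, with the group acting by right translations. Since $F$ has characteristic zero, Iwasawa algebras are noetherian. Admissible representations are therefore artinian, and their subquotients are admissible.

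Let $S$ be a maximal split torus whose apartment contains the special point defining $K$. Let $Z$ be its centralizer, $B=ZU$ a minimal parabolic subgroup, and $\Delta$ the set of simple roots. For $J\subset\Delta$ we have the standard parabolic subgroup $P_J=M_JN_J$ and the Weyl group $W_J$. A bar denotes the opposite group, and $\bar U^J=\bar U\cap M_J$. For a closed subgroup $H\subset G$ we put $H_0=H\cap K$. Then $G=BK$ and $P_{J,0}=M_{J,0}N_{J,0}$, and $M_{J,0}$ is a special parahoric subgroup of $M_J$. The group $Z_0$ has a normal Sylow pro-$p$-subgroup $Z^+$ with finite abelian quotient.

Let $M_J'$ be the group generated by $U\cap M_J$ and $\bar U^J$. As $\Theta$ runs over the connected components of $\Delta$, the groups $M'_\Theta$ are normal in $G$ and commute with each other. They contain representatives for $W_\Theta$, and $M'_\Theta$ is the normal closure of any one of its root groups \cite[II.3--II.5]{AHHV17a}.

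Finally let $\Lambda=\{\nu(\varpi):\nu\in X_*(S)\}$, which is central in $Z$, and put $s_\alpha=\alpha^\vee(\varpi)\in\Lambda\cap M'_{\{\alpha\}}$. We call $y\in\Lambda$ \emph{positive} if $|\alpha(y)|>1$ for all $\alpha\in\Delta$. Such a $y$ strictly contracts $\bar U_0$.

\subsection{Traces}
Let $N$ be the group of points of a unipotent $\Q_p$-group, and let $d(N)$ be its dimension over $\Q_p$. Write $N$ as an increasing union of compact open subgroups $N^{(n)}$. For a representation $X$ of $N$, or a bounded complex of representations, put
$$
T^i(N,X)={\varinjlim}_n H^i(N^{(n)},X),
$$
the transition maps being the corestrictions. We say $X$ is \emph{$N$-acyclic} if $T^i(N,X)=0$ for all $i$. These are the derived Jacquet functors up to a shift. Versions of the next lemma appear in \cite{Eme10b,Hau18,Hey23}.

\begin{lem}\label{T}
Let $N'\subset N$ be a normal algebraic subgroup. The isomorphisms below are natural in $X$.
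\begin{itemize}
\item[(a)] If $X$ is $N'$-acyclic, then it is $N$-acyclic.
\item[(b)] If $N'$ acts trivially on $X$, then $T^i(N,X)\simeq T^{i-d(N')}(N/N',X)$.
\item[(c)] Suppose $N,H\subset L$ are subgroups of $\bar U$ which are products of root groups (of non-divisible roots), and that $N$ is normal in $L$. For a bounded complex $X$ of $H$-representations,
$$
T^i(N,\ind_H^LX)\simeq\ind_{HN}^LT^i(N\cap H,X).
$$
\end{itemize}
\end{lem}

\begin{proof}
The groups $N^{(n)}$ are torsion-free and $p$-adic analytic, so they satisfy Poincar\'e duality in dimension $d(N)$ \cite{Laz65}. Duality turns corestriction into the natural map on homology. With $A(N)=\bigcup_nk[\![N^{(n)}]\!]$ we get
\begin{equation}\label{tor}
T^i(N,X)\simeq\Tor^{A(N)}_{d(N)-i}(k,X).
\end{equation}
Now $A(N)$ is flat over $A(N')$, and $k\otimes_{A(N')}A(N)=A(N/N')$. Hence
$$
k\otimes^{\mathbb L}_{A(N)}X\simeq k\otimes^{\mathbb L}_{A(N/N')}\big(k\otimes^{\mathbb L}_{A(N')}X\big).
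$$
This gives (a), and it reduces (b) to the assertion $k\otimes^{\mathbb L}_{A(N')}k=k$. By the same formula it suffices to check that assertion for $N'=\Q_p$. There it says $T^0(\Q_p,k)=0$, which holds because the transition maps are multiplication by $p$.

For (c), fix a positive $z$ and put $L^{(n)}=z^{-n}L_0z^n$, and likewise for $N$ and $H$. The group $\bar U_0$ is the product of its intersections with the root groups, in any order. So $HN\cap L^{(n)}=H^{(n)}N^{(n)}$, and consequently
\begin{equation}\label{inter}
N\cap HL^{(n)}=(N\cap H)N^{(n)}.
\end{equation}
The functions in $\ind_H^LX$ supported on $HL^{(n)}$ form the representation $\Ind_{H^{(n)}}^{L^{(n)}}X$, which is injective if $X$ is. After taking an injective resolution we may therefore assume that $i=0$ and that $X$ is a single representation.

The $N^{(n)}$-invariant functions $f$ supported on $HL^{(n)}$ form the space $\Ind_{H^{(n)}N^{(n)}}^{L^{(n)}}X^{N^{(n)}\cap H}$. The trace of such an $f$ to $N^{(n+1)}$ is supported on $HNL^{(n)}$, and its value at $u\in L^{(n)}$ is $\sum_{x\in N^{(n+1)}/N^{(n)}}f(xu)$. By (\ref{inter}) this is the trace of $f(u)$ from $N^{(n)}\cap H$ to $N^{(n+1)}\cap H$. Passing to the limit gives (c).
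\end{proof}

\subsection{Ordinary parts}\label{ord}
Let $R_J$ be the right adjoint of $\Ind_{P_J}^G$, and let $\varepsilon$ denote the counit. The functor $R_J$ preserves admissibility, and on admissible representations it is Emerton's functor of ordinary parts for $\bar P_J$. See \cite{Eme10a,Vig16} and \cite[\S1.2, Thm.~4.11]{AHV19}. We use this in the following form.

Let $X$ be admissible, and let $z\in\Lambda$ be central in $M_J$ and strictly contract $\bar N_{J,0}$. The operator
$$
h_z(x)={\sum}_{u\in\bar N_{J,0}/z\bar N_{J,0}z^{-1}}uzx
$$
on $X^{\bar N_{J,0}}$ is locally finite. For $v\in R_JX$ let $f_v\in\Ind_{P_J}^GR_JX$ be the function supported on $P_J\bar N_{J,0}$ with constant value $v$ on $\bar N_{J,0}$. Then $v\mapsto\varepsilon(f_v)$ identifies $R_JX$ with the Fitting summand of $X^{\bar N_{J,0}}$ on which $h_z$ is bijective. It is $M_{J,0}$-equivariant, and it carries the action of any such $z$ to $h_z$. Using the subgroups $z^{-n}\bar N_{J,0}z^n$ to compute $T^0$, we obtain
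\begin{equation}\label{RT}
R_JX\xrightarrow{\ \sim\ }X^{\bar N_{J,0}}[h_z^{-1}]\simeq T^0(\bar N_J,X).
\end{equation}

\section{The quotient by parabolic inductions}\label{quot}

A \emph{cube} is a commutative diagram $(A_J)_{J\subset\Delta}$ with maps $A_I\to A_J$ for $I\subset J$. Its total complex has $A_J$ in degree $|J|-|\Delta|$. The groups $H^{-1}$ and $H^0$ of the total complex are the kernel and the cokernel of $\varinjlim_{J\neq\Delta}A_J\to A_\Delta$.

Let $\Pi$ be an admissible representation of $G$ which is \emph{$K$-injective}, meaning that $\Pi|_K$ is an injective smooth representation. Put $\tau_J=R_J\Pi$. It is admissible, and it is $M_{J,0}$-injective because it is a summand of $\Pi^{\bar N_{J,0}}$. Right adjoints are transitive, so for $I\subset J$ we have counits $\varepsilon:\Ind_{P_I\cap M_J}^{M_J}\tau_I\to\tau_J$. They make
$$
\Pi_J=\Ind_{P_J}^G\tau_J
$$
into a cube with $\Pi_\Delta=\Pi$. We denote its total complex by $D(\Pi)$. It is a variant of the duality complex of Deligne--Lusztig \cite{DL82} and Aubert \cite{Aub95}, and the cancellation in Step 1 below is modeled on theirs.

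\begin{lem}\label{cell}
Identify $\ind_{\bar U^J}^{\bar U}\tau_J$ with the functions in $\Pi_J$ supported on $P_J\bar U$. The cone of the resulting map $\ind_{\bar U^J}^{\bar U}\tau_J\to\Pi$ is $\bar N_J$-acyclic.
\end{lem}

\begin{proof}
For $i>0$ the functor $T^i(\bar N_J,-)$ vanishes on the source by Lemma \ref{T}(c). It vanishes on $\Pi$, since $\Pi$ is injective over every conjugate of $\bar N_{J,0}$. For $i=0$, Lemma \ref{T}(c) identifies the induced map with (\ref{RT}).
\end{proof}

The complex $D(\Pi)$ need not be exact in negative degrees, since $\Pi$ may contain Steinberg representations. The following notion absorbs this defect. For a connected component $\Theta$ of $\Delta$, let $\fa_\Theta$ be the augmentation ideal of the abstract group algebra $k[M'_\Theta]$. As $M'_\Theta$ is generated by divisible groups, $\fa_\Theta^2=\fa_\Theta$. For a union $\Sigma$ of components put $\fa_\Sigma=\prod_{\Theta\subset\Sigma}\fa_\Theta\subset k[M'_\Sigma]$, the empty product being the unit ideal. This ideal is idempotent and invariant under conjugation by $G$. In particular, the modules killed by $\fa_\Sigma$ form a Serre subcategory.

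\begin{defn}
A representation of $G$ is \underline{negligible} if it is killed by $\fa_\Delta$. We let $X(\Pi)$ be the quotient of $H^0(D(\Pi))$ by its largest negligible subrepresentation.
\end{defn}

A representation $X$ has no nonzero negligible subrepresentation if and only if $X^{M'_\Theta}=0$ for every component $\Theta$. This is the case for $X(\Pi)$.

\begin{lem}\label{nomaps}
Let $J\subset J'$, let $\sigma$ be a representation of $P_{J'}$ which is trivial on $N_J$, and let $\Theta$ be a component of $\Delta$ not contained in $J$. Suppose $X^{M'_\Theta}=0$, and $R_{\Delta\smallsetminus\{\alpha\}}X=0$ for all $\alpha\in\Theta$. Then $\Hom_G(\Ind_{P_{J'}}^G\sigma,X)=0$.
\end{lem}

\begin{proof}
If some $\alpha\in\Theta$ is not in $J'$, the source is parabolically induced from $P_{\Delta\smallsetminus\{\alpha\}}$, and we use adjunction. If $\Theta\subset J'$, then $\sigma$ is trivial on a root group of $M'_\Theta$, and hence on $M'_\Theta$. This normal subgroup then acts trivially on the source.
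\end{proof}

We recall one consequence of the classification; see \cite[Thms.~3.1, 3.2]{AHV19}. If $\sigma'$ is an irreducible admissible representation of $M_I$, every irreducible subquotient of $\Ind_{P_I}^G\sigma'$ is a quotient of some $\Ind_{P_{J'}}^G\sigma$, where $\sigma$ is trivial on $N_J$ for a subset $J\subset I\cap J'$. The same then holds for any admissible $\sigma'$. Indeed $\sigma'$ has an ascending transfinite composition series, and $\Ind_{P_I}^G$ is exact and commutes with increasing unions.

\begin{prop}\label{exact}
Suppose $F\neq\Q_p$, and let $\Pi$ be admissible and $K$-injective. Then:
\begin{itemize}
\item[(a)] $H^j(D(\Pi))$ is negligible for $j<0$;
\item[(b)] $R_{\Delta\smallsetminus\{\alpha\}}X(\Pi)=0$ for all $\alpha\in\Delta$.
\end{itemize}
\end{prop}

\begin{proof}
For a union $\Sigma$ of components, let $D_\Sigma(\Pi)\subset D(\Pi)$ be the subcomplex formed by the $\Pi_J$ with $J\supset\Delta\smallsetminus\Sigma$. Write $H^j$ for its cohomology, and $X^j$ for the quotient of $H^j$ by the subspace killed by $\fa_\Sigma$. We prove, for all $G$ and $\Pi$, that
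$$
X^j=0\ \text{ for $j<0$},\qquad R_{\Delta\smallsetminus\{\alpha\}}X^0=0\ \text{ for $\alpha\in\Sigma$}.
$$
We use induction on the number of components of $\Sigma$, the case $\Sigma=\varnothing$ being trivial. Write $\Sigma=\Sigma'\sqcup\Theta$, where $\Theta$ is any one of the components. Put $r=|\Theta|$ and $\fb=\fa_{\Sigma'}$. By working \emph{modulo $\fb$} we mean ignoring the Serre subcategory of modules killed by $\fb$. (When $\Delta$ is connected nothing is ignored.) The constructions below involve only $M'_\Theta$, so they commute with the action of $M'_{\Sigma'}$.

For $I\subset\Theta$ let $\tilde I=I\cup(\Delta\smallsetminus\Theta)$ and $E_I=D_{\Sigma'}(\tau_{\tilde I})$. Then $D=D_\Sigma(\Pi)$ is the total complex of the $\Ind_{P_{\tilde I}}^GE_I$, with degrees shifted by $|I|-r$. By induction $E_I\to H^0(E_I)$ is a quasi-isomorphism modulo $\fb$. Hence, modulo $\fb$,
\begin{equation}\label{short}
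D\ \text{ is quasi-isomorphic to the total complex of }\ \big(\Ind_{P_{\tilde I}}^GH^0(E_I)\big)_{I\subset\Theta},
\end{equation}
which lives in degrees $[-r,0]$. Also, for $I\subset I'\subset\Theta$,
\begin{equation}\label{cone}
\text{the cone of }\ \ind_{\bar U^I}^{\bar U^{I'}}E_I\to E_{I'}\ \text{ is $(\bar U^{I'}\cap\bar N_I)$-acyclic.}
\end{equation}
This can be checked term by term. Since $M'_{\Sigma'}$ commutes with $\bar U^\Theta$, parabolic induction in the direction of $\Sigma'$ only tensors the map with the space of locally constant functions on a flag variety, on which $\bar U^\Theta$ acts trivially. So (\ref{cone}) follows from Lemma \ref{cell} applied to Levi subgroups.

Fix $\alpha\in\Theta$, and put $N=\bar N_{\Delta\smallsetminus\{\alpha\}}\subset\bar U^\Theta$ and $d=d(N)$. Each path in the Dynkin diagram starting at $\alpha$ gives a root in $N$. As $F\neq\Q_p$, we get $d\geq2r$.

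\medskip
\noindent\emph{Step 1: $\fb$ kills $T^i(N,D)$ for $i<d-r$, and in particular for $i\leq0$.}

Enumerate $W_\Theta=\{w_1,w_2,\ldots\}$ by increasing length, and choose representatives in $M'_\Theta$. Filter $\Ind_{P_{\tilde I}}^GE_I$ by the functions supported on the open sets $\bigcup_{i\leq n}P_{\tilde I}w_i\bar U^\Theta$. This is a filtration of $D$ by $\bar U^\Theta$-stable subcomplexes. It suffices to treat the graded piece $D_w$ attached to a given $w$.

Let $L=\{\beta\in\Theta:w^{-1}\beta>0\}$. The subset $I$ contributes to $D_w$ only if $w$ is minimal in $W_Iw$, that is if $I\subset L$. In that case the group $H_I=\bar U^\Theta\cap w^{-1}P_{\tilde I}w$ satisfies
$$
wH_Iw^{-1}=\bar U^I\ltimes U(w),\qquad U(w)=U\cap w\bar Uw^{-1}\subset N_{\tilde L},
$$
and $f\mapsto f(w\,\cdot)$ identifies the contribution with $\ind_{H_I}^{\bar U^\Theta}E_I$. Here $H_I$ acts through its quotient $\bar U^I$.

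Let $I\subset I'\subset L$, and let $f$ lie in the step of the filtration attached to $w$. For $u\in\bar U^\Theta$, the function $m\mapsto f(mwu)$ on $M_{\tilde I'}$ is supported on the open cell, because $\ell(vw)=\ell(v)+\ell(w)$ for $v\in W_{I'}$. So the maps in $D_w$ are induced by those in (\ref{cone}). We conclude that $D_w=\ind_{H_L}^{\bar U^\Theta}C$, where $C$ is the total complex of $(\ind_{\bar U^I}^{\bar U^L}E_I)_{I\subset L}$, with degrees still shifted by $|I|-r$.

Write $w(N\cap H_L)w^{-1}=N'\ltimes N''$ with $N'=wNw^{-1}\cap\bar U^L$ and $N''=wNw^{-1}\cap U(w)$. By Lemma \ref{T}(b),(c), the space $T^i(N,D_w)$ is compactly induced from $T^{i-d(N'')}(N',C)$. Let $\mu=w\omega$, where $\omega$ is the fundamental coweight dual to $\alpha$. The roots in $wNw^{-1}$ are those pairing negatively with $\mu$. Note that $\langle\beta,\mu\rangle\geq0$ for $\beta\in L$, and $\langle\beta,\mu\rangle\leq0$ for $\beta\in\Theta\smallsetminus L$. There are two cases.

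Suppose $\langle\beta,\mu\rangle>0$ for some $\beta\in L$. The complex $C$ is an iterated extension of shifts of the complexes $\ind_{\bar U^{I'}}^{\bar U^L}C_I$, where $I\subset L\smallsetminus\{\beta\}$, $I'=I\cup\{\beta\}$, and $C_I$ is the cone in (\ref{cone}). The group $\bar U^{I'}\cap\bar N_I$ is a normal subgroup of $N'\cap\bar U^{I'}$, and $N'$ is normal in $\bar U^L$. By Lemma \ref{T}(a),(c) we see that $C$ is $N'$-acyclic.

Otherwise $\mu$ is antidominant, so $N'=\{1\}$ and $d(N'')=d$. Then $T^{i-d}(N',C)=H^{i-d}(C)$, which is killed by $\fb$ when $i-d<-r$. This completes Step 1.

\medskip
\noindent\emph{Step 2: the cohomology of $D$.}

We first observe:
\begin{equation}\label{obs}
\text{if $\fa_\Sigma$ kills a representation $Y$ of $G$, then $\fb$ kills $T^i(N,Y)$ for $i<d$.}
\end{equation}
Indeed $Y=\fb Y$ modulo $\fb$, and $N$ acts trivially on $\fb Y$, so Lemma \ref{T}(b) applies.

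By (\ref{short}), $\fb$ kills $H^j$ for $j<-r$. Let $-r\leq j\leq0$, and assume $X^{j'}=0$ for all $j'<j$. We claim that $\fb$ kills $T^0(N,H^j)$. Consider the spectral sequence $T^a(N,H^b)\Rightarrow T^{a+b}(N,D)$. By Step 1 it is enough to see that the differentials leaving $T^0(N,H^j)$ vanish modulo $\fb$. Their targets are subquotients of $T^a(N,H^{j-a+1})$ for $a\geq2$. These vanish modulo $\fb$ if $a>r+1+j$, and also if $a<d$ by (\ref{obs}). Since $d\geq2r$, the only remaining case is $r=1$, $j=0$ and $a=d=2$.

In that case let $\sigma=H^0(E_\varnothing)$ and $P=P_{\Delta\smallsetminus\{\alpha\}}$. The projection $D\to(\Ind_P^G\sigma)[1]$ induces a map $H^{-1}\to\Ind_P^G\sigma$ which is injective modulo $\fb$. By (\ref{tor}), $T^2(N,-)$ is the functor of coinvariants. By naturality, our differential lands in the kernel of
$$
(H^{-1})_N\longrightarrow(\Ind_P^G\sigma)_N.
$$
The image of $\fb H^{-1}$ in $\Ind_P^G\sigma$ consists of $M'_\Theta$-invariant functions. Such a function is determined by its value at the reflection in $W_\Theta$, and this value depends only on its class in the $N$-coinvariants. So the kernel vanishes modulo $\fb$, and the claim is proved.

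Since $1<d$, (\ref{obs}) now shows that $\fb$ kills $T^0(N,X^j)$. By (\ref{RT}) it kills $R_{\Delta\smallsetminus\{\alpha\}}X^j$, and hence also the parabolic induction of this representation. No nonzero vector of $X^j$ is killed by $\fb$, so the counit is zero. Therefore
$$
R_{\Delta\smallsetminus\{\alpha\}}X^j=0\qquad\text{for all }\alpha\in\Theta.
$$

It remains to show $X^j=0$ if $j<0$. If not, $X^j$ contains an irreducible representation $Y$, which is not killed by $\fb$. By (\ref{short}), $Y$ is a subquotient of $\Ind_{P_{\tilde I}}^GH^0(E_I)$ for some $I\subsetneq\Theta$. By the classification it is a quotient of a representation as in Lemma \ref{nomaps}. That lemma, applied to $X^j$, gives a contradiction. As $\Theta$ was an arbitrary component of $\Sigma$, the induction is complete.
\end{proof}

\section{Locating the weights}\label{locate}

The group $\Lambda$ acts locally finitely on the admissible $Z$-representation $\tau_\varnothing=R_\varnothing\Pi$. Let $\tau^{\rm gen}$ be the sum of the generalized eigenspaces for those characters of $\Lambda$ which are nontrivial on every $s_\alpha$, $\alpha\in\Delta$. It is a $Z$-stable direct summand of $\tau_\varnothing$.

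\begin{defn}\label{abundant}
A representation $\Pi$ of $G$ is \underline{abundant} if it is admissible and $K$-injective, and $\tau^{\rm gen}$ contains every character of $Z_0$.
\end{defn}

We will compare the cube $(\Pi_J)$ with a cube of functions on a finite $p$-group.

\subsection{A cup product}
Let $\mathcal G$ be the smooth affine $\OO$-model of $\bf G$ with $\mathcal G(\OO)=K$. For $i=1,2$ let $K_i$ be the kernel of $K\to\mathcal G(\OO/\varpi^i)$, and let $U_i=U\cap K_i$. We put $\sU=U_0/U_2$. The normal pro-$p$ subgroup $K_1$ acts trivially on every weight.

The closure $\mathcal U$ of $U$ in $\mathcal G$ is smooth, and it is normalized by the split $\OO$-torus extending $S$ (see \cite{BT84}, or \cite[Prop.~2.1.8]{CGP15}). Hence the Hopf algebra $\OO[\mathcal U]$ is graded by the monoid $\mathbb N\Delta$, with $\OO$ in degree zero. Projection onto the degrees in $\mathbb NJ$ defines an endomorphism $\rho_J$ of $\mathcal U$. On $U$ it is the projection $U\to U\cap M_J$ with kernel $N_J$. The maps $\rho_J$ preserve $U_0$ and $U_2$, and $\rho_I\rho_J=\rho_{I\cap J}$.

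Consider the cubes
$$
\mathcal C_J=C^\infty(N_{J,0}\backslash U_0,k),\qquad\mathsf C_J=\mathcal C_J^{U_2}.
$$
They are the images of the commuting idempotents $\rho_J^*$ on $\mathcal C_\Delta$ and $\mathsf C_\Delta$. Each is therefore of the form $J\mapsto\bigoplus_{I\subset J}A^{(I)}$ as a cube of vector spaces, and so its total complex is exact in negative degrees. Let $Y$ and $\sY$ be the respective groups $H^0$. Both can be identified with the image of $\prod_\alpha(1-\rho^*_{\Delta\smallsetminus\{\alpha\}})$, so the map $\sY\to Y$ is injective.

Put $n=|\Delta|$. The exact sequence $0\to k=\mathsf C_\varnothing\to\cdots\to\mathsf C_\Delta\to\sY\to0$ gives, for any representation $V$ of $\sU$, a connecting map
$$
\partial:\Hom_{\sU}(V,\sY)\longrightarrow\Ext^n_{\sU}(V,k).
$$

\begin{lem}\label{cup}
If $F/\Q_p$ is ramified and $V$ is a weight, then $\partial\neq0$.
\end{lem}

\begin{proof}
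The cotangent space of $\mathcal U$ at the identity is a graded free $\OO$-module. For $\alpha\in\Delta$ choose $t_\alpha\in\OO[\mathcal U]$ of degree $\alpha$ which maps to a member of a homogeneous basis. Since $\alpha$ is indecomposable in $\mathbb N\Delta$, the function $t_\alpha$ is a homomorphism $\mathcal U\to\mathbb G_a$. It is trivial on $N_J$ whenever $\alpha\in J$. By smoothness $U_1/U_2$ is the Lie algebra of the special fiber. It is thus an elementary abelian $p$-group, and $(t_\alpha)_\alpha$ maps it onto $(\varpi\OO/\varpi^2\OO)^\Delta$.

By (\ref{RAM}), $\OO/\varpi^2$ is an $\mathbb F_p$-vector space. So there is an additive map $\theta:\OO/\varpi^2\to\mathbb F_p$ with $\theta(\varpi)=1$. Put $\xi_\alpha=\theta\circ t_\alpha\in\Hom(\sU,\mathbb F_p)$. Then $U_1/U_2$ has a subgroup $\mathsf A$ which $(\xi_\alpha)_\alpha$ maps isomorphically onto $\mathbb F_p^\Delta$.

Inside $\mathsf C_J$, take the span of the functions $\prod_{\alpha\in I}\xi_\alpha$ for $I\subset J$. These spans form a $\sU$-stable subcube. Its total complex is the tensor product of the complexes $[k\to k\oplus k\xi_\alpha]$. Hence the image $\eta\in\sY$ of $\prod_{\alpha\in\Delta}\xi_\alpha$ is $\sU$-invariant, and $\partial\eta\in H^n(\sU,k)$ is the cup product of the classes $\xi_\alpha$, up to sign. By the K\"unneth formula its restriction to $\mathsf A$ is nonzero.

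Since $\sU$ is a $p$-group, there is a nonzero $\sU$-invariant linear form $l:V\to k$. The group $\mathsf A$ acts trivially on $V$, so $l$ has an $\mathsf A$-equivariant section. Therefore $\partial(\eta\circ l)=l^*\partial\eta$ has nonzero restriction to $\mathsf A$.
\end{proof}

\subsection{Two maps of cubes}
Assume $F\neq\Q_p$, and let $\Pi$ be abundant. The socle of $C^\infty(Z_0,k)$ is the sum of the characters of $Z_0$, each occurring once. As $\tau^{\rm gen}$ is $Z_0$-injective, we can choose a $Z_0$-equivariant embedding
$$
a^\varnothing:C^\infty(Z_0,k)\hookrightarrow\tau^{\rm gen}.
$$
Consider the cube $\mathcal A_J=C^\infty(N_{J,0}\backslash K,k)=\Ind_{U_0}^K\mathcal C_J$. Its total complex is exact in negative degrees, and the same is true of its analogue for each Levi subgroup.

\begin{lem}\label{in}
There is a $K$-equivariant map of cubes $a_J:\mathcal A_J\to\Pi_J$ with $a_\varnothing=\Ind_{B_0}^K(a^\varnothing)$.
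\end{lem}

\begin{proof}
By induction on $|J|$ we construct $M_{J,0}$-equivariant maps $a^J:C^\infty(M_{J,0},k)\to\tau_J$ with the following property: for $I\subset J$, the restriction of $a^J$ to
$$
C^\infty\big((N_I\cap M_J)_0\backslash M_{J,0},k\big)=\Ind_{(P_I\cap M_J)_0}^{M_{J,0}}C^\infty(M_{I,0},k)
$$
is $\varepsilon\circ\Ind(a^I)$. The maps so prescribed for $I\subsetneq J$ are compatible, and they define a map on the colimit of these spaces. By exactness the colimit embeds in $C^\infty(M_{J,0},k)$. The map extends because $\tau_J$ is $M_{J,0}$-injective. Finally put $a_J=\Ind_{P_{J,0}}^K(a^J)$.
\end{proof}

\begin{lem}\label{out}
There is a $U_0$-equivariant map of cubes $b_J:\Pi_J\to\mathcal C_J$ such that $b_\varnothing a_\varnothing(f)=f(1)$ for all $f\in\mathcal A_\varnothing$. The induced map $\bar b:H^0(D(\Pi))\to Y$ factors through $X(\Pi)$.
\end{lem}

\begin{proof}
Let $E$ be an injective hull of $\tau^{\rm gen}$ as a $k[\Lambda]$-module. Each $s_\alpha-1$ is injective on $\tau^{\rm gen}$, and hence on $E$. Let $\lambda_\varnothing:\tau_\varnothing\to E$ be the projection onto $\tau^{\rm gen}$ followed by the inclusion. By induction on $|J|$ we construct $\Lambda$-equivariant maps $\lambda_J:\tau_J\to E$ such that
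$$
\lambda_J(\varepsilon(f))=\lambda_I(f(1))\qquad\text{for all $I\subset J$ and }f\in\Ind_{P_I\cap M_J}^{M_J}\tau_I.
$$
The right-hand sides for $I\subsetneq J$ define a $\Lambda$-equivariant map $\lambda'$ on the colimit of these induced representations. The kernel of the map from the colimit to $\tau_J$ is $H^{-1}(D(\tau_J))$. By Proposition \ref{exact}(a) for $M_J$, this kernel is negligible. It is therefore killed by $\prod(s_\alpha-1)$, where we pick one root $\alpha$ from each component of $J$. That element is injective on $E$, so $\lambda'$ vanishes on the kernel. As $E$ is injective, $\lambda'$ extends to $\tau_J$.

Choose a linear form $\kappa$ on $E$ with $\kappa(a^\varnothing(f))=f(1)$ for all $f\in C^\infty(Z_0,k)$. The maps
$$
b_J(f)(u)=\kappa\big(\lambda_J(f(u))\big)\qquad(f\in\Pi_J,\ u\in U_0)
$$
have the required properties.

For the last assertion, let $X'$ be the quotient of $H^0(D(\Pi))$ by the largest $G$-subrepresentation contained in $\ker\bar b$. It suffices to show that $X'^{M'_\Theta}=0$ for each component $\Theta$. This subspace is $G$-stable, so we only need to check that $\bar b$ vanishes on it. Lift an element $x$ of it to $\tilde x\in\Pi$, and put $J=\Delta\smallsetminus\Theta$. There is an $s\in S\cap M'_\Theta$ such that $s\tilde x$ is fixed by $N_{J,0}$. Since $N_{J,0}$ is normal in $U_0$, we get $b_\Delta(s\tilde x)\in\mathcal C_J$. But $s\tilde x$ is another lift of $x$, so $\bar b(x)=0$.
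\end{proof}

\begin{prop}\label{weights}
If $F/\Q_p$ is ramified and $\Pi$ is abundant, then $X(\Pi)$ contains every weight.
\end{prop}

\begin{proof}
The cube $\mathcal A_J^{K_2}=\Ind_{\sU}^{K/K_2}\mathsf C_J$ has a total complex which is exact in negative degrees, with $H^0=\Ind_{\sU}^{K/K_2}\sY$. We have two $\sU$-equivariant maps of cubes $\mathcal A_J^{K_2}\to\mathsf C_J$, namely restriction of functions to $U_0$, and $b_Ja_J$. They agree for $J=\varnothing$. Denote the induced maps on $H^0$ by ${\rm res}$ and $\overline{ba}$. By naturality of connecting maps,
$$
\partial({\rm res}\circ\varphi)=\partial(\overline{ba}\circ\varphi)\qquad\text{for all }\varphi\in\Hom_{\sU}\big(V,\Ind_{\sU}^{K/K_2}\sY\big).
$$
Let $V$ be a weight. By Lemma \ref{cup} and Frobenius reciprocity, there is a $K$-equivariant $\varphi$ for which the left-hand side is nonzero. Then $\overline{ba}\circ\varphi\neq0$. As $\sY$ embeds in $Y$, the composite
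$$
V\xrightarrow{\ \varphi\ }\Ind_{\sU}^{K/K_2}\sY\xrightarrow{\ a\ }X(\Pi)\xrightarrow{\ \bar b\ }Y
$$
is nonzero. Its first two arrows are $K$-equivariant.
\end{proof}

\section{Examples of abundant representations}\label{global}

In this section $F/\Q_p$ is arbitrary. If $\Gamma\subset G$ is a torsion-free cocompact lattice, the restriction of $C^\infty(\Gamma\backslash G,k)$ to $K$ is a finite sum of copies of $C^\infty(K,k)$. So this representation is admissible and $K$-injective.

\begin{prop}\label{lattice}
There is a torsion-free cocompact lattice $\Gamma\subset G$ for which $C^\infty(\Gamma\backslash G,k)$ is abundant.
\end{prop}

The proof counts periodic orbits of a positive element. We begin with some preparations.

\subsection{An arithmetic lattice}
Let $\iota:\tilde{\bf G}\to{\bf G}$ be the simply connected cover of the derived group. There is a semisimple $\Q$-group ${\bf H}\subset\GL_t$ such that ${\bf H}(\mathbb R)$ is compact and ${\bf H}_{\Q_p}\simeq{\rm Res}_{F/\Q_p}\tilde{\bf G}$. Indeed, each simple factor of $\tilde{\bf G}$ is the restriction of scalars of an absolutely almost simple group over a finite extension $F'$. We can write $F'=F''\otimes\Q_p$ for a totally real number field $F''$. By \cite[Thm.~B]{BH78} the group has an $F''$-form which is compact at every real place.

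Fix a prime $\ell_0\neq p$ and a compact open subgroup $K^p=\prod_{\ell\neq p}K_\ell$ of ${\bf H}(\mathbb A_f^p)$ with $K_{\ell_0}\subset1+\ell_0^2M_t(\mathbb Z_{\ell_0})$. Then $\Gamma_0={\bf H}(\Q)\cap K^p$ is a torsion-free cocompact lattice in $\tilde G$. For $\gamma\in\Gamma_0$ and $m\geq1$ we have $\gamma=\exp(\frac1m\log\gamma^m)$ in $M_t(\Q_{\ell_0})$. Two things follow. First, $m$-th roots in $\Gamma_0$ are unique. Second, $\gamma$ lies in $\Q_{\ell_0}[\gamma^m]\cap M_t(\Q)$, so
\begin{equation}\label{root}
\gamma\in\Q[\gamma^m].
\end{equation}
Let $\Lambda_c\subset\Lambda$ be the subgroup coming from central cocharacters. The map $\tilde G\times\Lambda_c\to G$ is proper with cocompact image. It embeds $\Gamma_1=\Gamma_0\times\Lambda_c$ as a torsion-free cocompact lattice in $G$. We map $\Gamma_1$ to $K^p$ through the first factor.

\subsection{Traces of Hecke operators}
Let $\II\subset K$ be the Iwahori subgroup containing $\bar U_0$, and let $\II^+$ be its pro-$p$ radical. With $U^+=U\cap\II$ we have $\II=\bar U_0Z_0U^+$ and $\II^+=\bar U_0Z^+U^+$. If $y$ is positive, then $\II y\II=\bar U_0yZ_0U^+$. For positive $y,y'$ we have $\II y\II y'\II=\II yy'\II$. The operators $h_y$ preserve $\II^+$-invariants and commute with $Z_0$, and $h_yh_{y'}=h_{yy'}$. This holds over any coefficient ring.

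The following fact is standard, cf.\ \cite{Cas77}.

\begin{lem}\label{conj}
If $y$ is positive, every $g\in\II y\II$ is $\II$-conjugate to an element of $yZ_0$.
\end{lem}

\begin{proof}
The element $g$ maps the compact set $\II B/B=\bar U_0B/B$ into itself. The image under $g^m$ is an $\II$-translate of $y^m\bar U_0y^{-m}B/B$, so these images shrink to a fixed point. After conjugating by an element of $\bar U_0$ we may assume $g\in B$. In the same way $g^{-1}$ has a fixed point in $U^+\bar B/\bar B$. After conjugating by an element of $U^+$ we get $g\in B\cap\bar B\cap\II y\II=yZ_0$.
\end{proof}

Fix a character $\psi$ of $Z_0$. Let $\mathcal W$ be the ring of Witt vectors of $k$, and view the Teichm\"uller lift $\tilde\psi$ as a character of $\II/\II^+=Z_0/Z^+$. Let $\rho$ be a representation of a finite quotient of $K^p$ on a finite free $\mathcal W$-module. We let $\mathcal S(\rho)$ be the module of functions $f:G\to\rho$ such that
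$$
f(\delta gi)=\tilde\psi(i)\rho(\delta)f(g)\qquad(\delta\in\Gamma_1,\ i\in\II).
$$
Since $\Gamma_1$ acts freely on $G/\II$ with finitely many orbits, $\mathcal S(\rho)$ is a finite sum of copies of $\rho$ as a $\mathcal W$-module.

For positive $y$, define $\phi_y$ on $\II y\II$ by $\phi_y(iyi')=\tilde\psi(ii')^{-1}$. Then $h_yf(x)=\sum_{g\in\II y\II/\II}\phi_y(g)f(xg)$. Summing the diagonal blocks gives
\begin{equation}\label{trace}
\tr\big(h_y\mid\mathcal S(\rho)\big)=\sum_{(\delta,x)\in\mathcal P(y)}\phi_y(x^{-1}\delta x)\tr\rho(\delta).
\end{equation}
Here $\mathcal P(y)$ is the finite set of $\Gamma_1$-orbits of pairs $(\delta,x)\in\Gamma_1\times G/\II$ with $x^{-1}\delta x\in\II y\II$. If $y\in\iota(\tilde G)$, every rational character of $G$ has absolute value $1$ on such a $\delta$, and so $\delta\in\Gamma_0$.

\subsection{Proof of Proposition \ref{lattice}}
If $\Delta=\varnothing$ we can take $\Gamma=\Gamma_1$, so assume $\Delta\neq\varnothing$. Choose a positive element $z_0$ in the group generated by the $s_\alpha$. Replacing it by a power, we may assume that $z_0s_A$ is positive for all $A\subset\Delta$, where $s_A=\prod_{\alpha\in A}s_\alpha$. Two of the cosets $z_0^i\II$ lie in the same $\Gamma_1$-orbit. Hence there is a power $z=z_0^i$, $i\geq1$, for which $\mathcal P(z)$ is non-empty. Fix an element $\gamma\in\Gamma_0$ occurring in it. Let $\mathcal P_\gamma\subset\mathcal P(z)$ consist of the pairs whose first entry is conjugate to $\gamma$ in $K^p$, and put $c=|\mathcal P_\gamma|\geq1$. Consider the operator
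$$
\Phi={\sum}_{A\subset\Delta}(-1)^{|A|}h_{zs_A}.
$$

\medskip
\noindent\underline{Claim}: \emph{$\Phi$ is not nilpotent on $\mathcal S(\rho)/p$ for some $\rho$.}
\medskip

Suppose it is nilpotent for every $\rho$. Choose $j$ with $p^{j+1}\nmid c$, and put $m=ep^j$ where $e=[Z_0:Z^+]$. The polynomial $\det(1-X\Phi^e)$ is congruent to $1$ modulo $p$, so its logarithm lies in $p\mathcal W[\![X]\!]$. The coefficient of $X^{p^j}$ shows that $\tr(\Phi^m)\equiv0\pmod{p^{j+1}}$.

Expand $\Phi^m=\sum_yc_yh_y$. The elements $y$ occurring here are positive, of the form $z^m\prod s_\alpha^{n_\alpha}$ with $n_\alpha\geq0$, and $c_{z^m}=1$. By (\ref{trace}),
\begin{equation}\label{cong}
\sum_yc_y\sum_{(\delta,x)\in\mathcal P(y)}\phi_y(x^{-1}\delta x)\,\vartheta(\delta)\equiv0\pmod{p^{j+1}}
\end{equation}
for every $\mathcal W$-linear combination $\vartheta$ of characters $\tr\rho$.

Write $g=g_pg_{p'}$ for the decomposition of an element of a profinite group into its $p$-part and its prime-to-$p$ part. Call a pair $(\delta,x)$ in (\ref{cong}) \emph{relevant} if $\delta_{p'}$ is conjugate to $(\gamma^m)_{p'}$ in $K^p$. Only finitely many pairs occur, so relevance can be tested in one finite quotient $\mathsf Q$ of $K^p$. Let $g\in\mathsf Q$ be the image of $\gamma^m$, let $\mathsf Z$ be the centralizer of $g_{p'}$, and let $\mathsf P$ be a Sylow $p$-subgroup of $\mathsf Z$. As in the proof of Brauer's induction theorem \cite[\S10.3]{Ser77}, we take $\vartheta$ to be the class function induced from the characteristic function of $g_{p'}\mathsf P$ on $\langle g_{p'}\rangle\times\mathsf P$. It is a $\mathcal W$-linear combination of monomial characters, and $\vartheta(\delta)=0$ for the irrelevant pairs. The value $\vartheta(g)$ is the number of fixed points of $g_p$ on $\mathsf Z/\langle g_{p'}\rangle\mathsf P$, which is prime to $p$.

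We now determine the relevant pairs $(\delta,x)\in\mathcal P(y)$. Suppose $v=(v_\ell)\in K^p$ conjugates $(\gamma^m)_{p'}$ to $\delta_{p'}$. As $K_{\ell_0}$ is a pro-$\ell_0$ group, $\delta=v_{\ell_0}\gamma^mv_{\ell_0}^{-1}$. By (\ref{root}) the element $\gamma'=v_{\ell_0}\gamma v_{\ell_0}^{-1}$ lies in $\Q[\delta]$. So $\gamma'\in{\bf H}(\Q)$ and $\gamma'^m=\delta$. For any $\ell\neq p$, the $p$-parts of elements of $K_\ell$ have finite order. Thus $\delta^{p^i}=v_\ell\gamma^{mp^i}v_\ell^{-1}$ for some $i$. Applying a rational polynomial which takes $\gamma^{mp^i}$ to $\gamma$, we obtain $\gamma'=v_\ell\gamma v_\ell^{-1}$. We conclude that $\gamma'$ lies in $\Gamma_0$ and is conjugate to $\gamma$ in $K^p$.

In particular $\delta$ and $\gamma^m$ have the same eigenvalues on ${\rm Lie}\,{\bf H}$. Multiply together those $p$-adic absolute values of eigenvalues which exceed $1$. By Lemma \ref{conj} we find that the modulus character of $B$ takes the same value on $y$ and $z^m$. Its values on the $s_\alpha$ are all strictly on the same side of $1$, so $y=z^m$.

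By Lemma \ref{conj} we can choose the representative $x$ so that $x^{-1}\delta x\in z^mZ_0$. The element $x^{-1}\gamma'x$ commutes with $x^{-1}\delta x$. So it normalizes the expanded and contracted subgroups $U$ and $\bar U$, and lies in $Z$. Write it as $zz'$. Then $z'^m\in Z_0$, so $z'$ is a compact element of $Z$ and fixes the apartment. It also lies in $\iota(\tilde G)$, which is contained in the kernel of the Kottwitz homomorphism. Hence $z'\in Z_0$. This shows that $(\gamma',x)\in\mathcal P_\gamma$. Moreover $\phi_y(x^{-1}\delta x)=\tilde\psi(z')^{-m}=1$, because $e$ divides $m$.

Conversely, every $(\gamma',x)\in\mathcal P_\gamma$ gives a relevant pair $(\gamma'^m,x)\in\mathcal P(z^m)$. Since roots in $\Gamma_0$ are unique, this is a bijection between $\mathcal P_\gamma$ and the set of relevant pairs. The left-hand side of (\ref{cong}) is therefore $c\,\vartheta(g)$. This is not divisible by $p^{j+1}$, and the claim follows.

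\medskip
Let $\Gamma_\psi\subset\Gamma_1$ be the kernel of a representation $\rho$ as in the claim. Then $\mathcal S(\rho)/p$ embeds in a sum of copies of the $(\II,\psi)$-eigenspace of $C^\infty(\Gamma_\psi\backslash G,k)$. That eigenspace therefore contains a common eigenvector of all the $h_y$, $y$ positive, on which $\Phi$ is nonzero. Some $h_{zs_A}$ is nonzero on it. By \S\ref{ord} it comes from a vector in $R_\varnothing C^\infty(\Gamma_\psi\backslash G,k)$ on which $Z_0$ acts by $\psi$ and $\Lambda$ acts by a character $\zeta$. The eigenvalue of $\Phi$ is $\zeta(z)\prod_\alpha(1-\zeta(s_\alpha))$, so $\zeta(s_\alpha)\neq1$ for all $\alpha$.

There are only finitely many $\psi$, and $R_\varnothing$ is left exact. So $\Gamma=\bigcap_\psi\Gamma_\psi$ has the required property. \qed

\section{Supersingular representations of a given weight}\label{concl}

We need two more results from \cite{AHHV17a}. The first is the filtration theorem \cite[Thm.~6]{AHHV17a}. It implies that if $\chi$ is \emph{not} supersingular, then there is a proper subset $J\subsetneq\Delta$ with the following property: $\chi\otimes\ind_K^GV$ has a finite filtration whose graded pieces are quotients of representations $\Ind_{P_{J'}}^G\sigma$, where $J'\supset J$ and $\sigma$ is trivial on $N_J$. The second is that an irreducible admissible representation is supersingular as soon as one of its weights has a supersingular eigenvalue \cite[I.5, Rem.~1]{AHHV17a}.

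\begin{thm}\label{main}
Let $\bf G$ be a connected reductive group over a ramified finite extension $F/\Q_p$. There is a cocompact lattice $\Gamma\subset G$ such that every weight $V$ is contained in an irreducible admissible supersingular subquotient of $C^\infty(\Gamma\backslash G,k)$.
\end{thm}

\begin{proof}
Choose $\Gamma$ as in Proposition \ref{lattice}, and let $\Pi=C^\infty(\Gamma\backslash G,k)$. By Proposition \ref{weights} the finite-dimensional space $\Hom_K(V,X(\Pi))$ is nonzero. An eigenvector for $\mathcal Z(V)$, with eigenvalue $\chi$, gives a nonzero map
$$
\chi\otimes\ind_K^GV\longrightarrow X(\Pi).
$$
If $\chi$ were not supersingular, Proposition \ref{exact}(b) and Lemma \ref{nomaps} would show that no graded piece of the source maps nontrivially to $X(\Pi)$. So $\chi$ is supersingular.

The image of the map is generated by $V$, and so it has an irreducible quotient $\pi$. This quotient contains $V$ with eigenvalue $\chi$. It is admissible, being a subquotient of $\Pi$. Hence $\pi$ is supersingular.
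\end{proof}

\begin{cor}
Under the same assumptions, $\pi(V,\chi)\neq0$ for every weight $V$ and every supersingular character $\chi$ of $\mathcal Z(V)$.
\end{cor}

\begin{proof}
Theorem \ref{main} gives this for one $\chi$. The supersingular characters are the characters of a quotient ring $R$ of $\mathcal Z(V)$, and $R\otimes_{\mathcal Z(V)}\ind_K^GV$ is a free $R$-module. See \cite[I.6]{AHHV17a} and the discussion following \cite[Question~12]{AHHV17b}. So if one fiber is nonzero, they all are.
\end{proof}

This completes the proof of Theorem \ref{intromain}.

\begin{rem}
Apart from the condition $F\neq\Q_p$ in Proposition \ref{exact}, ramification was used only to find the map $\theta$ in Lemma \ref{cup}. For an unramified $F\neq\Q_p$, the conclusion of Theorem \ref{main} therefore holds for every weight $V$ with $\partial\neq0$. We have not determined which weights satisfy this condition.
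\end{rem}

\end{document}
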